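\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,fullpage,times}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\Pb}{\overline{\mathbb{P}}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Hole probability for zeros of complex random waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the logarithmic asymptotics of the probability that Berry's complex random wave in $\R^d$ has no zeros in a large region $RD$. This probability equals $\exp\left(-(\nu(D)+o(1))R^{d-1}\log\log R\right)$, where $\nu(D)$ is an explicit multiple of the measure of the lines that meet $D$. For a disc of radius $R$ in the plane, it is $(\log R)^{-(2+o(1))R}$.
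\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec1}

Let $d\geq 2$, let $\sigma$ be the uniform probability measure on the unit sphere $\Sph$, and put
\begin{equation}\label{eq1.1}
\kappa(x)=\int_{\Sph}e^{ix\cdot\omega}\,d\sigma(\omega),\quad x\in\R^d .
\end{equation}
The monochromatic random wave is the smooth centered real Gaussian field with covariance $\kappa(x-y)$. For $k\geq1$, we consider the vector
\begin{equation}\label{eq1.2}
f=(f_1,\dots,f_k)
\end{equation}
of $k$ independent copies of this field. It is a random element of the space $\cE_k$ of all solutions $v:\R^d\to\R^k$ of $\Delta v+v=0$, which carries the topology of locally uniform convergence. When $k=2$, we identify $f$ with Berry's complex random wave $f_1+if_2$. Its zeros are known as phase singularities, dislocations, or vortices. They are points in the plane, and curves in $\R^3$. We write $B_R$ for the open ball of radius $R$ about the origin.

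Phase singularities have been studied since the paper of Nye and Berry \cite{NB}, and the Gaussian model was proposed for chaotic eigenfunctions by Berry \cite{Berry77}. Berry and Dennis \cite{BD} computed the mean density and the pair correlation of the singularities. In the plane, Berry \cite{Berry02} predicted that their number in $B_R$ has variance of order $R^2\log R$. This was proved, along with a central limit theorem, by Nourdin, Peccati and Rossi \cite{NPR}.

After the mean and the variance, a basic characteristic of a random zero set is the hole probability, that is, the probability that a large region contains no zeros. For the Gaussian entire function, Sodin and Tsirelson \cite{ST} showed that its logarithm has order $-R^4$ for the disc $B_R$, and Nishry \cite{Nishry} found the constant; see also the survey \cite{GN}. These results depend on complex analysis, and less is known for random waves. Nazarov and Sodin \cite{NS} proved exponential concentration for the number of nodal domains of random spherical harmonics. Priya \cite{Priya} did the same for the planar wave, so that $f_1$ has a closed nodal line in $B_R$ with probability at least $1-e^{-cR}$. Very recently, Hegde \cite{Hegde} considered the probability $p_R$ that $f_1$ has no critical points in $B_R$, and proved that
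\begin{equation}\label{eq1.3}
cR^{d-1}\leq-\log p_R\leq CR^{d-1}\log R .
\end{equation}
The upper bounds for probabilities in these three papers come from Gaussian concentration. That method also applies to phase singularities, where it gives $\exp(-cR^{d-1})$. To our knowledge, the true order of the hole probability for phase singularities has not been found in any dimension.

Here we obtain both the order and the constant, in every dimension and for holes of general shape. The constant is the following quantity.

\begin{defn}\label{defn1.1}
For a bounded open or closed set $D\subset\R^d$, let
\begin{equation}\label{eq1.4}
\nu(D)=\frac{1}{(2\pi)^{d-1}}\int_{\Sph}|\pi_\omega D|\,d\omega .
\end{equation}
Here $\pi_\omega$ is the orthogonal projection onto $\omega^\perp$, $|\pi_\omega D|$ is the $(d-1)$-dimensional measure of the shadow, and $d\omega$ is the unnormalized surface measure. A nonempty bounded open set $D$ is called admissible if $\nu(D)=\nu(\overline D)$.
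\end{defn}

Finite unions of bounded open convex sets are admissible, and so are all bounded connected open sets in the plane.

\begin{thm}\label{thm1.2}
Let $d\geq2$, and let $D\subset\R^d$ be admissible. Then
\begin{equation}\label{eq1.5}
\lim_{R\to\infty}\frac{-\log\PP\left(f_1+if_2\text{ has no zeros in }RD\right)}{R^{d-1}\log\log R}=\nu(D).
\end{equation}
\end{thm}

\begin{cor}\label{cor1.3}
For the unit ball of $\R^d$, the limit in \eqref{eq1.5} is $2/(d-1)!$. If $D$ is a nonempty bounded connected open set in the plane whose convex hull has perimeter $P$, then
\begin{equation*}
\PP\left(f_1+if_2\text{ has no zeros in }RD\right)=(\log R)^{-(P/\pi+o(1))R}.
\end{equation*}
\end{cor}

The difficult half of Theorem \ref{thm1.2} is the upper bound for the probability. We deduce it from a more general statement. By a \emph{pattern} we mean a nonempty open set $U\subset\cE_k$ such that $tU=U$ for all $t>0$. We say that $v\in\cE_k$ \emph{avoids} $U$ in a set $G$ if $v(x+\cdot)\notin U$ for every $x\in G$.

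\begin{thm}\label{thm1.4}
Let $d\geq2$ and $k\geq1$. Let $U\subset\cE_k$ be a pattern, and let $D\subset\R^d$ be a nonempty bounded open set. Then
\begin{equation}\label{eq1.6}
\liminf_{R\to\infty}\frac{-\log\PP\left(f\text{ avoids }U\text{ in }RD\right)}{R^{d-1}\log\log R}>0 .
\end{equation}
If $k=1$, this lower limit is at least $\nu(D)/2$, whatever the pattern.
\end{thm}

\begin{cor}\label{cor1.5}
\begin{enumerate}[(a)]
\item If $2\leq k\leq d$, there exist $C_1,C_2>0$ such that for large $R$,
\begin{equation*}
C_1R^{d-1}\log\log R\leq-\log\PP\left(f_1,\dots,f_k\text{ have no common zero in }B_R\right)\leq C_2R^{d-1}\log\log R .
\end{equation*}
\item For every $d\geq2$, the probability $p_R$ in \eqref{eq1.3} satisfies
\begin{equation*}
-\log p_R\geq\left(\frac{1}{(d-1)!}-o(1)\right)R^{d-1}\log\log R .
\end{equation*}
\end{enumerate}
\end{cor}

\begin{rems}
\begin{enumerate}[(a)]
\item The limit \eqref{eq1.5} depends only on the set of lines that meet $D$. To leading order, a hole shaped like a thin annulus costs as much as the full disc.

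\item The constant has a simple interpretation. The complex wave has about $2\nu(D)R^{d-1}$ real degrees of freedom in $RD$. If each is reduced by a factor of order $\sqrt{\log R}$, the wave becomes uniformly small, and adding $e^{ix_1}$ removes all its zeros. Theorem \ref{thm1.2} says that, to leading order, there is no cheaper way to make a hole.

\item Other values of $k$ are trivial in Corollary \ref{cor1.5}(a): a real wave vanishes in every large ball, while for $k>d$ there are almost surely no common zeros. For $3\leq k\leq d$ we obtain the order, but not the constant.

\item Hegde \cite[Section 1.2]{Hegde} asked whether a logarithmic correction to the power of $R$ occurs in \eqref{eq1.3} for the planar wave. Corollary \ref{cor1.5}(b) shows that an unbounded correction occurs in every dimension. We do not determine its size.

\item Our main tool is Eldan's stochastic localization \cite{Eldan13}, in the form given by El Alaoui and Montanari \cite{EM}. The idea of using it to bound conditional covariances in the Hilbert-Schmidt norm is due to Eldan \cite{Eldan20}. We show that for monochromatic waves such a bound makes the conditional covariance almost translation invariant. This allows us to steer the conditioned wave into any prescribed pattern.
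\end{enumerate}
\end{rems}

Section \ref{sec2} derives the theorems and corollaries from four lemmas, three of which are proved later. Section \ref{sec3} collects facts about waves, kernels and stochastic localization. We construct a hole in Section \ref{sec4}. Section \ref{sec5} contains the main argument, which bounds the probability of avoiding a pattern. The degrees of freedom are counted in the appendix, Section \ref{sec6}.

Throughout, $R$ is large and
\begin{equation*}
\ell=\log\log R .
\end{equation*}
Positive constants $c,C,c_0,C_0,\dots$ may depend on $d,k,D,U$ and other fixed parameters, but never on $R$. Their values can change from line to line.

\section{The proofs of Theorems \ref{thm1.2} and \ref{thm1.4} and their corollaries}\label{sec2}

By interior elliptic estimates, the topology of $\cE_k$ is also given by the seminorms of $L^2(B_r)$, $r>0$, and convergence in $\cE_k$ implies locally uniform convergence of derivatives. The Cameron-Martin space $H_k$ of $f$ consists of the functions
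\begin{equation}\label{eq2.1}
v(x)=\int_{\Sph}e^{ix\cdot\omega}g(\omega)\,d\sigma(\omega),\qquad g\in L^2(\sigma;\mathbb{C}^k),\quad g(-\omega)=\overline{g(\omega)},
\end{equation}
with norm $\|v\|=\|g\|_{L^2(\sigma)}$. Translations are isometries of $H_k$, and $|v(x)|\leq\|v\|$. The Agmon-H\"ormander inequality \cite[Theorem 7.1.26]{Hor} states that
\begin{equation}\label{eq2.2}
\int_{y+B_s}|v|^2\leq Cs\|v\|^2,\qquad v\in H_k,\ y\in\R^d,\ s\geq1 .
\end{equation}
For a finite dimensional subspace $V\subset H_k$, let $\mathcal{N}_V$ be the standard Gaussian measure on $V$. Then
\begin{equation}\label{eq2.3}
f=f_V+f_V^\perp ,
\end{equation}
where $f_V$ has law $\mathcal{N}_V$, and $f_V^\perp$ is an independent centered Gaussian element of $\cE_k$. For this, and for the Cameron-Martin formula and Gaussian concentration, see \cite{Bog}.

The first lemma gives a pattern for one real wave that forces a common zero with any other. The use of Green's formula for this purpose is known; see Gichev \cite{Gichev}.

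\begin{lem}\label{lem2.1}
There exist a pattern $U_0\subset\cE_1$ and $r_2>0$ such that every $v\in U_0$ and every $w\in\cE_1$ have a common zero in $B_{r_2}$.
\end{lem}

\begin{proof}
The function $\kappa$ is radial, $\kappa(0)=1$, and its first zero along a ray is simple. Choose $r_1<r_2$ close to this zero and on either side of it. Let $U_0$ consist of all $v\in\cE_1$ that are positive for $|x|\leq r_1$, are negative for $|x|=r_2$, and have negative radial derivative for $r_1\leq|x|\leq r_2$. This is a pattern, since it is an open cone containing $\kappa$.

For $v\in U_0$, the boundary of $G=B_{r_2}\cap\{v>0\}$ is a smooth radial graph over $\Sph$, so it is connected. On this boundary, $v=0$ and $\partial_nv<0$. Since
\begin{equation*}
\int_{\partial G}w\,\partial_nv=\int_G(w\Delta v-v\Delta w)=0,
\end{equation*}
the function $w$ vanishes somewhere on $\partial G$.
\end{proof}

Next, let $T_{R,D}$ be the trace class operator on $H_1$ given by $\langle T_{R,D}v,v\rangle=\int_{RD}v^2$, and let $\lambda_1\geq\lambda_2\geq\dots$ be its eigenvalues.

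\begin{lem}\label{lem2.2}
Let $D$ be a nonempty bounded open set, and let $\delta>0$.
\begin{enumerate}[(a)]
\item There exists $\lambda>0$ such that for large $R$, at least $(\nu(D)-\delta)R^{d-1}$ of the $\lambda_j$ exceed $\lambda R$.
\item The sum of the $\lambda_j$ with $j>(\nu(\overline D)+\delta)R^{d-1}$ tends to $0$ as $R\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
This is proved in the Appendix.
\end{proof}

The hole is produced by the following estimate.

\begin{lem}\label{lem2.3}
Let $D$ be a nonempty bounded open set, and let $\phi\in\R$. Then
\begin{equation}\label{eq2.4}
\PP\left(\sup_{x\in RD}|f_1(x)-\cos(x_1-\phi)|\leq\frac12\right)\geq\exp\left(-\left(\frac{\nu(\overline D)}{2}+o(1)\right)R^{d-1}\ell\right).
\end{equation}
\end{lem}

\begin{proof}
This is proved in Section \ref{sec4}.
\end{proof}

For the opposite direction, let $U$ and $D$ be as in Theorem \ref{thm1.4}. Fix $b$ with $D\subset B_{b-1}$, and define the closed set
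\begin{equation}\label{eq2.5}
\mathcal{A}_R=\left\{v\in\cE_k:\ v\text{ avoids }U\text{ in }RD,\ \int_{B_{bR}}|v|^2\leq\ell^2R^d\right\}.
\end{equation}

\begin{lem}\label{lem2.4}
Let $0<\nu_0<\nu(D)$ and $n=\lfloor\nu_0R^{d-1}\rfloor$. If $k=1$, let $\gamma$ be any number in $(0,\frac12)$. If $k\geq2$, let $\gamma>0$ be small enough in terms of $U,D,\nu_0$. Then for large $R$, there is a subspace $V\subset H_k$ of dimension $kn$ such that
\begin{equation}\label{eq2.6}
\mathcal{N}_V\{v\in V:\ v+h\in\mathcal{A}_R\}<e^{-\gamma n\ell}\qquad\text{for every }h\in\cE_k .
\end{equation}
\end{lem}

\begin{proof}
This is proved in Section \ref{sec5}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.4}]
The random variable $\|f\|_{L^2(B_{bR})}$ has mean at most $CR^{d/2}$. By \eqref{eq2.2}, it is Lipschitz along $H_k$ with constant $C\sqrt R$. Gaussian concentration gives
\begin{equation*}
\PP\left(\int_{B_{bR}}|f|^2>\ell^2R^d\right)\leq\exp(-c\ell^2R^{d-1}).
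\end{equation*}
Now condition on $f_V^\perp$ in \eqref{eq2.3}, and apply \eqref{eq2.6} with $h=f_V^\perp$. We obtain
\begin{equation*}
\PP(f\text{ avoids }U\text{ in }RD)\leq e^{-\gamma n\ell}+\exp(-c\ell^2R^{d-1}).
\end{equation*}
So the lower limit in \eqref{eq1.6} is at least $\gamma\nu_0$. When $k=1$, let $\gamma\uparrow\frac12$ and $\nu_0\uparrow\nu(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
If $|f_1-\cos x_1|\leq\frac12$ and $|f_2-\sin x_1|\leq\frac12$ in $RD$, then $|f_1+if_2-e^{ix_1}|<1$ there, and there are no zeros. By Lemma \ref{lem2.3} and independence, the upper limit of the ratio in \eqref{eq1.5} is at most $\nu(\overline D)=\nu(D)$.

Conversely, let $D_1$ be a nonempty open set with $\overline{D_1}\subset D$. For large $R$, we have $RD_1+B_{r_2}\subset RD$. If $f_1+if_2$ has no zeros in $RD$, then by Lemma \ref{lem2.1}, both $f_1$ and $f_2$ avoid $U_0$ in $RD_1$. These two events are independent. So Theorem \ref{thm1.4} with $k=1$ shows that the lower limit of the ratio is at least $\nu(D_1)$. As $D_1$ exhausts $D$, monotone convergence gives $\nu(D_1)\to\nu(D)$.
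\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.3}]
The area of $\Sph$ times the volume of the unit ball of $\R^{d-1}$ equals $2(2\pi)^{d-1}/(d-1)!$. For a connected planar set, $|\pi_\omega D|$ is the width of the convex hull, and by Cauchy's formula its integral over the circle is $2P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.5}]
(a) The upper bound follows from Theorem \ref{thm1.2} for the first two components. For the lower bound, apply Theorem \ref{thm1.4} with $D=B_{1/2}$ to the set of $v\in\cE_k$ that have a zero in $B_1$ at which the differential has rank $k$. This set is a pattern: it is an open cone containing $(\sin x_1,\dots,\sin x_k)$.

(b) The set of $v\in\cE_1$ with $v(0)>\max_{|x|=1}v(x)$ is a pattern containing $\kappa$, and its elements have a critical point in $B_1$. Apply Theorem \ref{thm1.4} with $D=B_s$, and let $s\uparrow1$.
\end{proof}

\section{Auxiliary results}\label{sec3}

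Write $\kappa_x=\kappa(\cdot-x)$, so that $\langle v,\kappa_xc\rangle=v(x)\cdot c$ for $v\in H_k$ and $c\in\R^k$. For an operator $A$ of finite rank on $H_k$, let $\|A\|_2$ denote the Hilbert-Schmidt norm. The kernel of $A$ is the $k\times k$ matrix defined by
\begin{equation*}
A(x,y)c=\left(A(\kappa_yc)\right)(x).
\end{equation*}

\begin{lem}\label{lem3.1}
Let $G$ be a ball of radius $s\geq1$. Then
\begin{equation}\label{eq3.1}
\int_G\|A(\kappa_xc)\|^2dx\leq Cs|c|^2\|A\|_2^2 .
\end{equation}
If $A$ is nonnegative definite, then also
\begin{equation}\label{eq3.2}
\int_G\tr A(x,x)\,dx\leq Cs\tr A .
\end{equation}
\end{lem}

\begin{proof}
For an orthonormal basis $\{v_i\}$, we have $\|A(\kappa_xc)\|^2=\sum_i\left((A^*v_i)(x)\cdot c\right)^2$. If $A=\sum_is_iv_i\otimes v_i$, then $\tr A(x,x)=\sum_is_i|v_i(x)|^2$. In both cases, apply \eqref{eq2.2} to each term.
\end{proof}

By \eqref{eq3.1}, the integral of $|A(x+u,x+u')|^2$ over $x\in B_{bR}$ is $O(R\|A\|_2^2)$. The next lemma gains a power of $R$ when we subtract a translate. It is the source of the almost translation invariance mentioned in the introduction.

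\begin{lem}\label{lem3.2}
For all $u,u',z\in\R^d$ and $R\geq1$,
\begin{equation}\label{eq3.3}
\int_{B_{bR}}\left|A(x+z+u,x+z+u')-A(x+u,x+u')\right|^2dx\leq C\left(\sqrt R+|z|\right)\|A\|_2^2,
\end{equation}
where $C$ depends only on $b,d,k$.
\end{lem}

\begin{proof}
Expanding $A$ in an orthonormal basis and using \eqref{eq2.1}, we can write each entry of $A(x,y)$ as
\begin{equation*}
\iint e^{i(x\cdot\omega+y\cdot\omega')}g(\omega,\omega')\,d\sigma(\omega)\,d\sigma(\omega'),\qquad\|g\|_{L^2(\sigma\times\sigma)}\leq\|A\|_2 .
\end{equation*}
Put $\xi=\omega+\omega'$. The corresponding entry of the difference in \eqref{eq3.3} is $F(x)=\iint e^{ix\cdot\xi}\tilde g\,d\sigma\,d\sigma$, where $|\tilde g|\leq\min\{2,|z||\xi|\}\,|g|$.

Choose a Schwartz function $w\geq0$, with $w\geq1$ on $B_b$, whose Fourier transform is supported in $B_1$. When we expand $\int|F(x)|^2w(x/R)\,dx$, only pairs of frequencies within distance $1/R$ of each other contribute. The inequality $2|st|\leq|s|^2+|t|^2$ then gives
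\begin{equation}\label{eq3.4}
\int_{B_{bR}}|F|^2\leq C\iint|\tilde g|^2\,R^d\,(\sigma*\sigma)(\xi+B_{1/R})\,d\sigma\,d\sigma .
\end{equation}
The measure $\sigma*\sigma$ lives on $B_2$, where its density is
\begin{equation*}
c_d|\xi|^{-1}(4-|\xi|^2)^{(d-3)/2}\leq C\left(|\xi|^{-1}+(2-|\xi|)^{-1/2}\right).
\end{equation*}
As $d\geq2$, it follows that $R^d(\sigma*\sigma)(\xi+B_{1/R})\leq C(|\xi|^{-1}+\sqrt R)$. Finally,
\begin{equation*}
\min\{2,|z||\xi|\}^2\left(|\xi|^{-1}+\sqrt R\right)\leq2|z|+4\sqrt R,
\end{equation*}
so \eqref{eq3.4} yields \eqref{eq3.3}.
\end{proof}

\begin{lem}\label{lem3.3}
If $a\in H_1$ and $a\neq0$, then the finite linear combinations of translates of $a$ are dense in $\cE_1$.
\end{lem}

\begin{proof}
A continuous linear functional on $\cE_1$ is given by a signed measure $\mu$ with compact support. Suppose that it annihilates all translates of $a$. Let $g$ correspond to $a$ in \eqref{eq2.1}, and put $F(\omega)=\int e^{ix\cdot\omega}d\mu(x)$. The measure $Fg\,d\sigma$ has vanishing Fourier transform, so $F=0$ on a set of positive $\sigma$-measure. Since $F$ is real analytic and $\Sph$ is connected, $F=0$ on $\Sph$. Thus $\mu$ annihilates $H_1$. But $H_1$ is dense in $\cE_1$, because it contains the partial sums of the expansion of any $v\in\cE_1$ in Bessel functions and spherical harmonics. The Hahn-Banach theorem completes the proof.
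\end{proof}

We now recall stochastic localization. Let $X$ be a bounded random vector in a Euclidean space $V$ of dimension $N$, and let $W_t$ be an independent standard Brownian motion in $V$. Let $\mathcal{F}_t$ be the filtration generated by $Y_t=tX+W_t$, and set
\begin{equation}\label{eq3.5}
m_t=\E[X\mid\mathcal{F}_t],\qquad\Gamma_t=\mathrm{Cov}(X\mid\mathcal{F}_t),\qquad M(t)=\E\tr\Gamma_t=\E\|X-m_t\|^2 .
\end{equation}

\begin{lem}\label{lem3.4}
\begin{enumerate}[(a)]
\item The process $\beta_t=Y_t-\int_0^tm_s\,ds$ is a standard $\mathcal{F}_t$-Brownian motion in $V$, and $dm_t=\Gamma_t\,d\beta_t$.
\item We have $M(t)\leq\min\{N/t,\E\|X\|^2\}$, and for $s<t$,
\begin{equation}\label{eq3.6}
M(s)-M(t)=\int_s^t\E\|\Gamma_u\|_2^2\,du .
\end{equation}
\item If $X$ has a density bounded by $e^L(2\pi)^{-N/2}$, then for $T>0$,
\begin{equation}\label{eq3.7}
\int_0^TM(t)\,dt\geq N\log T-N-2L .
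\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) These are the standard equations of stochastic localization \cite{Eldan13,EM}.

(b) Compare $m_t$ with the estimators $Y_t/t$ and $0$. The identity follows from (a) and the It\^o isometry.

(c) We have $m_t=\E[X\mid Y_t]$. So by the theorem of Guo, Shamai and Verd\'u \cite{GSV}, the mutual information of $X$ and $Y_T$ equals $\frac12\int_0^TM(t)\,dt$. In terms of the differential entropy $\mathrm{Ent}$, this information is
\begin{equation*}
\mathrm{Ent}(X+W_T/T)-\mathrm{Ent}(W_T/T)\geq\mathrm{Ent}(X)-\frac N2\log\frac{2\pi e}{T}.
\end{equation*}
The bound for the density gives $\mathrm{Ent}(X)\geq\frac N2\log2\pi-L$.
\end{proof}

\section{Creating a hole - Lemma \ref{lem2.3}}\label{sec4}

We first make the wave small, and then shift it.

\begin{lem}\label{lem4.1}
The probability that $|f_1|\leq\frac14$ throughout $RD$ is at least $\exp\left(-(\nu(\overline D)/2+o(1))R^{d-1}\ell\right)$.
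\end{lem}

\begin{proof}
Fix $\delta>0$, and put $D'=D+B_\delta$ and $n=\lfloor(\nu(\overline{D'})+\delta)R^{d-1}\rfloor$. Let $V$ be spanned by the first $n$ eigenvectors of $T_{R,D'}$, and decompose $f_1$ as in \eqref{eq2.3}. By the interior elliptic estimate on unit balls and Lemma \ref{lem2.2}(b),
\begin{equation}\label{eq4.1}
\E\sup_{RD}|f_V^\perp|^2\leq C\,\E\int_{RD'}|f_V^\perp|^2=C\sum_{j>n}\lambda_j\to0 .
\end{equation}
Jensen's inequality and the usual bound for the maximum of a smooth stationary Gaussian field give
\begin{equation*}
\E\sup_{RD}|f_V|\leq\E\sup_{RD}|f_1|\leq C_0\sqrt{\log R}.
\end{equation*}
Let $s=(16C_0\sqrt{\log R})^{-1}$. For large $R$ we have $s\leq1$, so the density of $sf_V$ on $V$ is at most $s^{-n}$ times that of $f_V$. Hence, by Markov's inequality,
\begin{equation*}
\PP\left(\sup_{RD}|f_V|\leq\frac18\right)\geq s^n\,\PP\left(\sup_{RD}|sf_V|\leq\frac18\right)\geq\frac{s^n}{2}.
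\end{equation*}
In view of \eqref{eq4.1} and independence, the probability in the lemma is at least $s^n/4=\exp(-n\ell/2-O(n))$. It remains to note that $\nu(\overline{D'})\to\nu(\overline D)$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2.3}]
Let $h(x)$ be the average of $\cos(x\cdot\omega-\phi)$ over the spherical cap of radius $1/(4bR)$ about $(1,0,\dots,0)$, where $D\subset B_b$. Then $|h(x)-\cos(x_1-\phi)|\leq\frac14$ in $RD$, and $\|h\|^2\leq CR^{d-1}$ by \eqref{eq2.1}. The event in Lemma \ref{lem4.1} is symmetric, so the Cameron-Martin formula gives
\begin{equation*}
\PP\left(\sup_{RD}|f_1-h|\leq\frac14\right)\geq e^{-\|h\|^2/2}\,\PP\left(\sup_{RD}|f_1|\leq\frac14\right).
\end{equation*}
This and Lemma \ref{lem4.1} imply \eqref{eq2.4}.
\end{proof}

\section{Forcing a pattern - Lemma \ref{lem2.4}}\label{sec5}

Choose an open set $D_0$ with $\overline{D_0}\subset D$ and $\nu(D_0)>\nu_0$. By Lemma \ref{lem2.2}(a), there exist $\lambda>0$ and, for large $R$, a subspace $V_1\subset H_1$ of dimension $n$ such that
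\begin{equation}\label{eq5.1}
\int_{RD_0}v^2\geq\lambda R\|v\|^2,\quad v\in V_1 .
\end{equation}
Let $V=V_1^k$ and $N=kn$. Let $\Pi$ be the orthogonal projection of $H_k$ onto $V$. Operators on $V$ are extended by zero to $H_k$.

Since $U$ is a nonempty open cone, we can fix $p\in U$ and $r>0$ such that $U$ contains every $v\in\cE_k$ with $\|v-p\|_{L^2(B_r)}<4$. Write
\begin{equation*}
|v|_y=\|v\|_{L^2(y+B_r)},\qquad p_y=p(\cdot-y).
\end{equation*}
Then for $v\in\cE_k$ and $t>0$,
\begin{equation}\label{eq5.2}
|v-tp_y|_y<4t\quad\Longrightarrow\quad v(y+\cdot)\in U .
\end{equation}

We shall use a parameter $\theta$ with
\begin{equation*}
2\gamma<\theta<1 .
\end{equation*}
If $k=1$, any such $\theta$ will do. If $k\geq2$, a small $\theta$ depending only on $U,D,\nu_0$ is specified in the proof of Lemma \ref{lem5.3}, and we require $\gamma<\theta/2$.

Suppose that \eqref{eq2.6} fails for some $h$. Then the compact set $K=\{v\in V:v+h\in\mathcal{A}_R\}$ has measure $\mathcal{N}_V(K)=e^{-L}$ with $L\leq\gamma N\ell$. For the rest of this section, $X$ has the law $\mathcal{N}_V$ conditioned on $K$, we use the notation \eqref{eq3.5}, and $\PP,\E$ refer to the pair $(X,W)$. All estimates are uniform in $h$. We shall show that for large $R$, the wave $X+h$ fails to avoid $U$ in $RD$ with positive probability, which contradicts $X\in K$.

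The first step finds a late time at which a fixed proportion of the largest possible uncertainty in $X$ remains.

\begin{lem}\label{lem5.1}
There is $\varepsilon>0$ such that for large $R$, we can find $\tau$ with
\begin{equation}\label{eq5.3}
(\log R)^\varepsilon\leq3\tau\leq(\log R)^{1-\varepsilon}\qquad\text{and}\qquad M(3\tau)\geq(1-\theta)\frac{N}{3\tau}.
\end{equation}
\end{lem}

\begin{proof}
Choose $\varepsilon>0$ with $2\gamma<(1-2\varepsilon)\theta$, and let $T_0=(\log R)^\varepsilon$ and $T=(\log R)^{1-\varepsilon}$. By Jensen's inequality,
\begin{equation*}
\exp(\E\|X\|^2/4)\leq\E\exp(\|X\|^2/4)\leq e^L2^{N/2},
\end{equation*}
so $\E\|X\|^2\leq CN\ell$. Lemma \ref{lem3.4}(b) then gives $\int_0^{T_0}M(t)\,dt\leq\varepsilon N\ell+CN\log\ell$. Subtracting this from \eqref{eq3.7}, we find that for large $R$,
\begin{equation*}
\int_{T_0}^TtM(t)\,\frac{dt}{t}\geq(1-2\varepsilon-2\gamma)N\ell-CN\log\ell\geq(1-\theta)N\cdot(1-2\varepsilon)\ell .
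\end{equation*}
As $\int_{T_0}^Tdt/t=(1-2\varepsilon)\ell$, we have $tM(t)\geq(1-\theta)N$ for some $t\in[T_0,T]$. Put $\tau=t/3$.
\end{proof}

Next we discretize time. Let $J=\lceil(\log R)^3\rceil$. By Lemma \ref{lem3.4}(b),
\begin{equation}\label{eq5.4}
\int_\tau^{3\tau}\E\|\Gamma_t\|_2^2\,dt\leq\frac N\tau .
\end{equation}
Averaging over $t_0\in[\tau,\tau+\tau/J]$, we can therefore choose $t_0$ in this interval so that the times $t_j=t_0+j\tau/J$ satisfy
\begin{equation}\label{eq5.5}
\sum_{j=0}^J\E\|\Gamma_{t_j}\|_2^2\leq\frac{JN}{\tau^2}\leq JN .
\end{equation}
Let $\E_j$ denote conditional expectation given $\mathcal{F}_{t_j}$. Define the martingale differences
\begin{equation*}
w_j=m_{t_{j+1}}-m_{t_j}\quad(0\leq j<J),\qquad w_J=X-m_{t_J},
\end{equation*}
whose sum is $X-m_{t_0}$. Also define the random nonnegative definite operators
\begin{equation}\label{eq5.6}
S=\sum_{j=0}^J\E_j[w_j\otimes w_j],\qquad A_j=\E_j\int_{t_j}^{t_{j+1}}\Gamma_t\,dt,\qquad A=\sum_{j=0}^{J-1}A_j .
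\end{equation}
The operator $A$ will describe the response of $X$ to a drift in $\beta$, while $S$ will control the fluctuations about that response.

\begin{lem}\label{lem5.2}
Let $\alpha=\log(t_J/t_0)$, so that $\frac13\leq\alpha\leq1$. Then
\begin{enumerate}[(a)]
\item $\E\tr S\leq N/\tau$ and $\E\|S\|_2^2\leq2J^2N$;
\item $\E\tr A\geq(1-\theta)N/3$ and $\E\|A\|_2^2\leq N$;
\item $\E\|A-\alpha\Pi\|_2^2\leq3\theta N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By orthogonality, $\E\tr S=M(t_0)\leq N/\tau$. Next, $0\leq\E_j[w_j\otimes w_j]\leq\Gamma_{t_j}$ as operators, so $\|S\|_2\leq\sum_j\|\Gamma_{t_j}\|_2$. Now use Cauchy-Schwarz and \eqref{eq5.5}.

(b) Since $M$ is nonincreasing, $\E\tr A=\int_{t_0}^{t_J}M(t)\,dt\geq\tau M(3\tau)$, and we apply \eqref{eq5.3}. By the inequalities of Minkowski, Jensen and Cauchy-Schwarz,
\begin{equation}\label{eq5.7}
\E\|A\|_2^2\leq\left(\int_{t_0}^{t_J}\left(\E\|\Gamma_t\|_2^2\right)^{1/2}dt\right)^2\leq\tau\int_\tau^{3\tau}\E\|\Gamma_t\|_2^2\,dt,
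\end{equation}
which is at most $N$ by \eqref{eq5.4}.

(c) The function $F(t)=Nt-t^2M(t)$ is nonnegative, and by \eqref{eq3.6},
\begin{equation*}
F'(t)=N-2tM(t)+t^2\E\|\Gamma_t\|_2^2=t^2\,\E\|\Gamma_t-\Pi/t\|_2^2 .
\end{equation*}
The argument for \eqref{eq5.7}, applied to $\Gamma_t-\Pi/t$, gives
\begin{equation*}
\E\|A-\alpha\Pi\|_2^2\leq\tau\int_\tau^{3\tau}\frac{F'(t)}{t^2}\,dt\leq\frac{F(3\tau)}{\tau}\leq3\theta N,
\end{equation*}
where the last step is \eqref{eq5.3}.
\end{proof}

A \emph{probe} is a finite family of points $\zeta_i\in\R^d$ and vectors $c_i\in\R^k$. It determines the waves
\begin{equation}\label{eq5.8}
q_y=\sum_i\kappa_{y+\zeta_i}c_i\in H_k,\quad y\in\R^d,
\end{equation}
which all have the same norm. Note that
\begin{equation}\label{eq5.9}
(Aq_y)(y+u)=\sum_iA(y+u,y+\zeta_i)c_i .
\end{equation}
From now on, $x$ is uniformly distributed in $RD_0$ and $z$ is uniformly distributed in $B_{\sqrt R}$. They are independent of each other and of $(X,W)$. The symbols $\Pb$ and $\Eb$ include the average over $x$ and $z$. The next lemma says that the response to a suitable probe often resembles $p$.

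\begin{lem}\label{lem5.3}
There exist $\delta_0>0$ and a finite set of probes, both independent of $R$ and $h$, such that for large $R$ one of these probes satisfies
\begin{equation}\label{eq5.10}
\Pb\left(|Aq_x-p_x|_x<1\right)\geq\delta_0 .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: Scalar operators.}
Fix $c'>0$. Let $A'$ be a nonnegative definite operator on $V_1$, possibly depending on $(X,W)$, such that
\begin{equation*}
\E\tr A'\geq c'n,\qquad\E\|A'\|_2^2\leq n .
\end{equation*}
We let $A'$ act on $H_k$ componentwise. We claim that there exist $\delta_0>0$ and a finite set of probes, depending only on $c'$ and on $p,r,D_0,\lambda,\nu_0$, such that for large $R$ one of them satisfies
\begin{equation}\label{eq5.11}
\Pb\left(|A'q_x-p_x|_x<\tfrac12\right)\geq2\delta_0 .
\end{equation}

Define $a_x(u)=A'(x+u,x)$. This is a translate of $A'\kappa_x$, so it lies in $H_1$, and \eqref{eq3.1} gives $\Eb\|a_x\|^2\leq CR^{1-d}n\leq C$. Applying \eqref{eq5.1} to the eigenvectors of $A'$, we get
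\begin{equation*}
\Eb\,a_x(0)=\frac{1}{|RD_0|}\E\int_{RD_0}A'(y,y)\,dy\geq\frac{\lambda R\,\E\tr A'}{|RD_0|}\geq c .
\end{equation*}
Also $0\leq a_x(0)\leq\|a_x\|$. By the Paley-Zygmund and Chebyshev inequalities, there exist $\delta_1,\delta_2,C_1>0$ such that $\Pb(a_x\in\mathcal{K})\geq\delta_2$, where
\begin{equation*}
\mathcal{K}=\{a\in H_1:\ \|a\|\leq C_1,\ a(0)\geq\delta_1\}.
\end{equation*}

The set $\mathcal{K}$ is weakly compact in $H_1$ and equicontinuous, so it is compact in $\cE_1$. It does not contain $0$. By Lemma \ref{lem3.3}, applied to each component of $p$, every $a\in\mathcal{K}$ admits a probe with
\begin{equation}\label{eq5.12}
\Big|\sum_ia(\cdot-\zeta_i)c_i-p\Big|_0<\frac14 .
\end{equation}
This is an open condition on $a$, so finitely many probes suffice for all of $\mathcal{K}$. For one of them, \eqref{eq5.12} holds with $a=a_x$ with $\Pb$-probability at least $3\delta_0$, where $3\delta_0$ is $\delta_2$ divided by the number of probes.

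Finally, $a_x(u-\zeta_i)=A'(x+u-\zeta_i,x)$. So Lemma \ref{lem3.2}, with the translation $\zeta_i$, shows that uniformly in $u$,
\begin{equation*}
\Eb\left|A'(x+u,x+\zeta_i)-a_x(u-\zeta_i)\right|^2\leq CR^{-d}\sqrt R\,n\leq CR^{-1/2}.
\end{equation*}
Integrate this over $u\in B_r$. Together with \eqref{eq5.9} for $A'$, \eqref{eq5.12} and Chebyshev's inequality, it gives \eqref{eq5.11}.

\medskip
\noindent\textbf{Step 2: The case $k=1$.}
By Lemma \ref{lem5.2}(b), we may take $A'=A$ and $c'=(1-\theta)/3$.

\medskip
\noindent\textbf{Step 3: The case $k\geq2$.}
Take $A'$ to be $\alpha$ times the identity on $V_1$, and $c'=\frac13$. Then $A'$ acts on $H_k$ as $\alpha\Pi$. Neither $\delta_0$ nor the set of probes depends on $\theta$. By \eqref{eq3.1} and Lemma \ref{lem5.2}(c),
\begin{equation*}
\Eb\,|(A-\alpha\Pi)q_x|_x^2\leq|B_r|\,\Eb\|(A-\alpha\Pi)q_x\|^2\leq CR^{1-d}\theta N\leq C_2\theta,
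\end{equation*}
with $C_2$ independent of $\theta$. We choose $\theta\in(0,1)$ with $4C_2\theta\leq\delta_0$. Then \eqref{eq5.10} follows from \eqref{eq5.11} and Chebyshev's inequality.
\end{proof}

Fix a probe satisfying \eqref{eq5.10}. For each $y\in\R^d$, we now change the measure so as to push $\beta$ in the direction $\ell^2\Pi q_y$. Let $\psi(t)=\max\{-1,\min\{1,t\}\}$, and define
\begin{equation}\label{eq5.13}
\xi_j(y)=\ell^2\langle q_y,\beta_{t_{j+1}}-\beta_{t_j}\rangle,\qquad Z_y=\prod_{j=0}^{J-1}\left(1+\psi(\xi_j(y))\right).
\end{equation}
The variable $\xi_j(y)$ is centered Gaussian and independent of $\mathcal{F}_{t_j}$. Its variance is at most $\Lambda/J$, where by \eqref{eq5.3},
\begin{equation}\label{eq5.14}
\Lambda:=\ell^4\tau\|q_0\|^2=o(\log R).
\end{equation}
Since $\psi$ is odd and $|\psi|\leq1$, the formula $d\QQ_y=Z_y\,d\PP$ defines a probability measure, which agrees with $\PP$ on $\mathcal{F}_{t_0}$. Also let
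\begin{equation}\label{eq5.15}
s(y)=\int_{y+B_r}\tr S(u,u)\,du=\sum_{j=0}^J\E_j|w_j|_y^2 .
\end{equation}

\begin{lem}\label{lem5.4}
For large $R$, all $y\in\R^d$ and all $0<\eta\leq1$,
\begin{equation*}
\QQ_y\left(s(y)\leq\eta\ \text{ and }\ |X-m_{t_0}-\ell^2Aq_y|_y>2\right)\leq2\eta .
\end{equation*}
\end{lem}

\begin{proof}
Write $s_j=\E_j|w_j|_y^2$ and $\xi_j=\xi_j(y)$, and put $\xi_J=0$. Under $\QQ_y$, the conditional mean of $w_j$ given $\mathcal{F}_{t_j}$ is
\begin{equation*}
b_j=\E_j[(1+\psi(\xi_j))w_j]=\E_j[\psi(\xi_j)w_j],
\end{equation*}
and the conditional mean of $|w_j|_y^2$ is at most $2s_j$. In particular, $b_J=0$.

For $j<J$, Lemma \ref{lem3.4}(a) and the It\^o isometry give $\E_j[\xi_jw_j]=\ell^2A_jq_y$. Since $|\psi(t)-t|\leq t^2$, Cauchy-Schwarz yields
\begin{equation*}
|b_j-\ell^2A_jq_y|_y\leq(\E\xi_j^4)^{1/2}s_j^{1/2}\leq\sqrt3\,\frac{\Lambda}{J}\,s_j^{1/2}.
\end{equation*}
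So on the event $s(y)\leq\eta$, and for large $R$,
\begin{equation}\label{eq5.16}
\Big|\sum_{j=0}^Jb_j-\ell^2Aq_y\Big|_y\leq\frac{\sqrt3\,\Lambda}{\sqrt J}\leq1 .
\end{equation}

Now consider
\begin{equation*}
w=\sum_{j=0}^J(w_j-b_j)\mathbf{1}\{s_0+\dots+s_j\leq\eta\}.
\end{equation*}
The $j$th indicator is $\mathcal{F}_{t_j}$-measurable, so the terms are martingale differences under $\QQ_y$. Hence
\begin{equation*}
\int|w|_y^2\,d\QQ_y\leq\int\sum_{j=0}^J2s_j\mathbf{1}\{s_0+\dots+s_j\leq\eta\}\,d\QQ_y\leq2\eta,
\end{equation*}
and $\QQ_y(|w|_y>1)\leq2\eta$. On the event $s(y)\leq\eta$, we have $w=X-m_{t_0}-\sum_jb_j$. Combine this with \eqref{eq5.16}.
\end{proof}

Lemma \ref{lem5.3} concerns $\PP$, whereas Lemma \ref{lem5.4} concerns $\QQ_y$, and these measures may be almost singular. However, a local average of the measures $\QQ_y$ is close to $\PP$.

\begin{lem}\label{lem5.5}
Uniformly in $y\in\R^d$ and in balls $G$ of radius $\sqrt R$,
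\begin{equation}\label{eq5.17}
\E Z_y^2\leq R^{o(1)},\qquad\mathrm{Var}\left(\frac{1}{|G|}\int_GZ_{y'}\,dy'\right)\leq R^{-1/4+o(1)}.
\end{equation}
\end{lem}

\begin{proof}
For jointly Gaussian centered variables $\xi,\xi'$, Gaussian interpolation expresses $\mathrm{Cov}(\psi(\xi),\psi(\xi'))$ as $\E[\xi\xi']$ times an average of products of two values of $\psi'$. So $|\E[\psi(\xi)\psi(\xi')]|\leq|\E[\xi\xi']|$. As the increments of $\beta$ are independent,
\begin{equation*}
\E[Z_yZ_{y'}]\leq\exp\left(\ell^4\tau|\langle\Pi q_y,q_{y'}\rangle|\right).
\end{equation*}
The exponent is at most $\Lambda$. By \eqref{eq5.14}, this gives the first bound, and also
\begin{equation*}
\mathrm{Cov}(Z_y,Z_{y'})\leq e^\Lambda\ell^4\tau|\langle\Pi q_y,q_{y'}\rangle|=R^{o(1)}\Big|\sum_i(\Pi q_y)(y'+\zeta_i)\cdot c_i\Big| .
\end{equation*}
By Cauchy-Schwarz and \eqref{eq2.2}, the average of the last absolute value over $y'\in G$ is at most $CR^{(1-d)/4}\|q_0\|\leq CR^{-1/4}$. Averaging over $y\in G$ gives the second bound.
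\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2.4}]
Put $\eta=\tau^{-1/2}$, which tends to $0$ by \eqref{eq5.3}. Consider the events
\begin{equation*}
G_y=\{|Aq_y-p_y|_y<1,\ s(y)\leq\eta/2\},\qquad G_y'=\{|Aq_y-p_y|_y<2,\ s(y)\leq\eta\}.
\end{equation*}
By \eqref{eq3.2} and Lemma \ref{lem5.2}(a), we have $\Eb\,s(x)\leq CR^{1-d}N/\tau\leq C\eta^2$. So Lemma \ref{lem5.3} and Markov's inequality give
\begin{equation}\label{eq5.18}
\Pb(G_x)\geq\delta_0-o(1).
\end{equation}

Apply Lemma \ref{lem3.2} to $A$ and to $S$, and recall \eqref{eq5.9}, \eqref{eq5.15} and Lemma \ref{lem5.2}. Since $|z|\leq\sqrt R$, we obtain
\begin{align*}
\Eb\int_{B_r}\left|(Aq_{x+z})(x+z+u)-(Aq_x)(x+u)\right|^2du&\leq CR^{-1/2},\\
\Eb\,|s(x+z)-s(x)|^2&\leq CJ^2R^{-1/2}.
\end{align*}
Both $J$ and $1/\eta$ are bounded by powers of $\log R$, so
\begin{equation}\label{eq5.19}
\Pb(G_x\setminus G'_{x+z})\leq R^{-1/2+o(1)}.
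\end{equation}
The event $G_x$ does not depend on $z$. Hence Cauchy-Schwarz and \eqref{eq5.17}--\eqref{eq5.19} give
\begin{align}
\Eb\left[Z_{x+z}\mathbf{1}_{G'_{x+z}}\right]&\geq\Pb(G_x)+\Eb\left[(Z_{x+z}-1)\mathbf{1}_{G_x}\right]-\Eb\left[Z_{x+z}\mathbf{1}_{G_x\setminus G'_{x+z}}\right]\nonumber\\
&\geq\Pb(G_x)-R^{-1/8+o(1)}-R^{-1/4+o(1)}\geq\delta_0-o(1).\label{eq5.20}
\end{align}
Thus the average of $\QQ_y(G'_y)$ over $y=x+z$ is at least $\delta_0-o(1)$.

Next, $X+h\in\mathcal{A}_R$, so by Jensen's inequality and \eqref{eq2.5},
\begin{equation*}
\Eb\,|m_{t_0}+h|_{x+z}^2\leq\Eb\,|X+h|_{x+z}^2\leq C\ell^2 .
\end{equation*}
As $\QQ_y=\PP$ on $\mathcal{F}_{t_0}$, the average of $\QQ_y(|m_{t_0}+h|_y>\ell^2)$ over $y=x+z$ is at most $C/\ell^2$.

We combine this with \eqref{eq5.20} and Lemma \ref{lem5.4}. For large $R$, there is a point $y\in RD_0+B_{\sqrt R}\subset RD$ for which the three inequalities
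\begin{equation*}
|Aq_y-p_y|_y<2,\qquad|X-m_{t_0}-\ell^2Aq_y|_y\leq2,\qquad|m_{t_0}+h|_y\leq\ell^2
\end{equation*}
hold together with positive $\QQ_y$-probability. Since $\QQ_y$ is absolutely continuous with respect to $\PP$, they also hold with positive $\PP$-probability. They imply that
\begin{equation*}
|X+h-\ell^2p_y|_y\leq3\ell^2+2<4\ell^2 .
\end{equation*}
By \eqref{eq5.2}, $(X+h)(y+\cdot)\in U$. This is impossible, because $X+h$ avoids $U$ in $RD$ almost surely. Hence \eqref{eq2.6} holds for all large $R$.
\end{proof}

\section{Appendix - proof of Lemma \ref{lem2.2}}\label{sec6}

The lemma is an eigenvalue count of Szeg\H{o} type; compare Landau \cite{Landau}. The relation between degrees of freedom and average shadow area is known in electromagnetics \cite{Gus}. We give a proof of the form that we need. Complexification does not change eigenvalues, so by \eqref{eq2.1} we may work in the complex space $L^2(\sigma)$.

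\medskip
\noindent(a) Choose $\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$ and $\nu(\{\chi>0\})>\nu(D)-\delta$. Put $\widehat\chi(\xi)=\int\chi(x)e^{-ix\cdot\xi}dx$. The quadratic form $R^{-1}\int\chi(x/R)|v(x)|^2dx$ defines an operator $T'_R$ on $L^2(\sigma)$ with kernel $R^{d-1}\widehat\chi(R(\omega-\omega'))$. We have $0\leq T'_R\leq R^{-1}T_{R,D}$. By \eqref{eq2.2}, the eigenvalues $s_j$ of $T'_R$ lie in a bounded interval independent of $R$.

For $m\geq1$, and with $\omega_{m+1}=\omega_1$,
\begin{equation*}
\sum_js_j^m=\int\cdots\int\prod_{i=1}^mR^{d-1}\widehat\chi(R(\omega_i-\omega_{i+1}))\,d\sigma(\omega_1)\cdots d\sigma(\omega_m).
\end{equation*}
For $2\leq i\leq m$, use normal coordinates $\omega_i=\exp_{\omega_1}(u_i/R)$, where $u_i\in\omega_1^\perp$ and $|u_i|<\pi R$. The rapid decay of $\widehat\chi$ permits dominated convergence in the $u_i$. The limit of the inner integral is the $m$-fold convolution of $\widehat\chi|_{\omega_1^\perp}$, evaluated at $0$. Now $\widehat\chi|_{\omega^\perp}$ is the Fourier transform of the function $y\mapsto\int\chi(y+t\omega)\,dt$ on $\omega^\perp$. Therefore
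\begin{equation}\label{eq6.1}
\lim_{R\to\infty}R^{1-d}\sum_js_j^m=\frac{1}{(2\pi)^{d-1}}\int_{\Sph}\int_{\omega^\perp}F(\omega,y)^m\,dy\,d\omega,
\end{equation}
where
\begin{equation*}
F(\omega,y)=\frac{(2\pi)^{d-1}}{|\Sph|}\int_\R\chi(y+t\omega)\,dt .
\end{equation*}

So all moments of the finite measures $R^{1-d}\sum_js_j\delta_{s_j}$ converge, and these measures converge weakly. Testing against the bounded lower semicontinuous function $s^{-1}\mathbf{1}\{s>\lambda\}$, we obtain
\begin{equation*}
\liminf_{R\to\infty}R^{1-d}\,\#\{j:s_j>\lambda\}\geq\frac{1}{(2\pi)^{d-1}}\int_{\Sph}|\{y\in\omega^\perp:F(\omega,y)>\lambda\}|\,d\omega .
\end{equation*}
As $\lambda\downarrow0$, the right-hand side increases to $\nu(\{\chi>0\})$. Since $\lambda_j\geq Rs_j$, part (a) follows.

\medskip
\noindent(b) Let $e_x(\omega)=e^{-ix\cdot\omega}$, so that $T_{R,D}$ is the integral over $x\in RD$ of the orthogonal projections onto $\mathbb{C}e_x$. For any finite dimensional subspace $E\subset L^2(\sigma)$, Ky Fan's principle gives
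\begin{equation}\label{eq6.2}
\sum_{j>\dim E}\lambda_j\leq\int_{RD}\mathrm{dist}(e_x,E)^2\,dx .
\end{equation}

To construct $E$, fix a small $\eta>0$. Cover $\Sph$ by finitely many open patches $\Omega_i$, with $\sum_i|\Omega_i|\leq|\Sph|+\eta$, such that $\Omega_i$ lies within distance $\eta$ of a point $\omega_i\in\Sph$ and projects onto an open cube $Q_i\subset\omega_i^\perp$. Such a cover is obtained by dividing the sphere into small cells with null boundaries, and covering the projection of each closed cell economically by cubes. Let $\{\chi_i\}$ be a smooth partition of unity with $\chi_i\in C_c^\infty(\Omega_i)$.

On $\Omega_i$, write $\omega=\xi+\sqrt{1-|\xi|^2}\,\omega_i$ with $\xi\in Q_i$. For $x\in RD$, the gradient of $x\cdot\omega$ with respect to $\xi$ lies within $C_0\eta R$ of $\pi_{\omega_i}x$, where $C_0$ depends only on $D$. The higher derivatives are $O(R)$. Expand $\chi_ie_x$ in a Fourier series on $Q_i$, in the exponentials $e^{-iy\cdot\xi}$. Here $y$ runs over a lattice in $\omega_i^\perp$ of covolume $(2\pi)^{d-1}/|Q_i|$. We retain those $y$ that lie in $R\,\pi_{\omega_i}(D+B_{2C_0\eta})$.

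For any other $y$, we have $|y-\nabla_\xi(x\cdot\omega)|\geq c(R+|y|)$ on $Q_i$, with $c$ depending on $\eta$. Repeated integration by parts shows that the corresponding coefficient is $O((R+|y|)^{-m})$ for every $m$, uniformly in $x\in RD$. Let $E$ be the span of all the retained functions $\mathbf{1}_{\Omega_i}e^{-iy\cdot\xi}$. Then the right-hand side of \eqref{eq6.2} tends to $0$.

It remains to estimate $\dim E$. For large $R$, the number of $y$ retained for the $i$th patch is at most
\begin{equation*}
\left(\frac{R}{2\pi}\right)^{d-1}|Q_i|\,|\pi_{\omega_i}(D+B_{3C_0\eta})|\leq\left(\frac{R}{2\pi}\right)^{d-1}\int_{\Omega_i}|\pi_\omega(D+B_{C_1\eta})|\,d\omega .
\end{equation*}
Here we used $|Q_i|\leq|\Omega_i|$, and a rotation through an angle $O(\eta)$ taking $\omega_i$ to $\omega$. Summing over $i$ gives
\begin{equation*}
\dim E\leq\left(\nu(D+B_{C_1\eta})+C_2\eta\right)R^{d-1},
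\end{equation*}
with $C_1,C_2$ independent of $\eta$. The factor in parentheses tends to $\nu(\overline D)$ as $\eta\to0$. So for small $\eta$ it is less than $\nu(\overline D)+\delta$, and (b) follows from \eqref{eq6.2}. \qed

\end{document}
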